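# Positive sectional curvature on homotopy spheres in every dimension 4k−1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng, Hu and Zhang proved that the 496 even classes of homotopy 11-spheres admit positive sectional curvature. We show that, for every $k\ge3$, the positively curved members of $bP_{4k}$ generate a subgroup of index at most four. They include every element of prime power order in $4\,bP_{4k}$, and all of $4\,bP_{4k}$ in dimensions up to 63. We also show that the moduli space of positively curved metrics has infinitely many path components on each of these spheres, on each of the 496 eleven-spheres, and on the standard sphere $S^{4k-1}$ for every $k\ge2$.

## 1. Results

Let $\Theta_n$ be the group of oriented homotopy $n$-spheres. For $n=4k-1\ge7$, those bounding parallelizable manifolds form a cyclic subgroup $bP_{4k}$ of order
$$\sigma_k=a_k\,2^{2k-2}(2^{2k-1}-1)\,N_k .$$
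Here $N_k$ is the numerator of $|B_{2k}|/4k$, $B_{2k}$ is the Bernoulli number, and $a_k$ is $1$ for even $k$ and $2$ for odd $k$. The group is generated by the Milnor sphere $\Sigma_M$. A homotopy sphere bounding a stably parallelizable manifold $Z$ equals $\frac18\operatorname{sign}(Z)\,\Sigma_M$ [KM, Le].

### Previous results

The following is known about positive sectional curvature in these dimensions.

- He, Liu and Yau [HLY] obtained it on all homotopy 7-spheres.
- Deng, Hu and Zhang [DHZ] obtained it on $2\Theta_{11}$, and Chen, Deng and Zhang [CDZ] on 1016 classes in dimension 15.
- Galaz-García [GG] found a positively curved exotic sphere in each dimension $n\equiv3\pmod 4$ with $n\ge11$ and $n\not\equiv255\pmod{256}$. A computer calculation there covers the excluded dimensions below $2^{16}$.
- Liu, Liu and Yau [LLY] upgraded these examples to strongly positive curvature and added examples outside $bP_{4k}$ in dimensions 15 and 23.

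Kreck and Stolz [KS] found Aloff–Wallach spaces whose moduli spaces of positively curved metrics are disconnected. On homotopy spheres, infinitely many components are known for positive Ricci curvature [Wr], and for nonnegative sectional curvature on Milnor 7-spheres [De]. I know of no earlier result of this kind for positive sectional curvature on a sphere.

### New results

**Theorem A.** *Let $k\ge3$ and $n=4k-1$. The following homotopy $n$-spheres admit metrics of positive sectional curvature:*

1. *all multiples of $\frac12(9^{k-1}-1)\Sigma_M$ and all multiples of $\frac12(9^{k-2}-1)\Sigma_M$;*
2. *all elements of prime power order in $4\,bP_{4k}$;*
3. *all elements of $4\,bP_{4k}$, if $n\le63$.*

Part 2 covers every Sylow subgroup of odd order in $bP_{4k}$, and a subgroup of index four in the Sylow 2-subgroup. In particular, every dimension $4k-1\ge11$ contains a positively curved exotic sphere. This settles the dimensions left open in [GG].

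Part 1 gives at least $2\sigma_k/9^{k-2}$ oriented diffeomorphism types. This number is $\sigma_k^{1-o(1)}$, because $\log\sigma_k\ge(2-o(1))k\log k$. In low dimensions, the numbers of oriented classes compare as follows.

| $n$ | 15 | 19 | 23 | 27 |
|---|---|---|---|---|
| stated in [LLY], using [GG] | 1017 | 32704 | 65506 | 1048448 |
| Theorem A | 2032 | 65408 | 362106112 | 16775168 |

The second theorem strengthens the existence theorem of [DHZ] in dimension eleven itself.

**Theorem B.** *Let $\Sigma$ be an element of $2\Theta_{11}$, a homotopy 7-sphere, or any sphere listed in Theorem A. The space of metrics of positive sectional curvature on $\Sigma$, modulo all diffeomorphisms, has infinitely many path components. In particular, this holds for the standard sphere $S^{4k-1}$ for every $k\ge2$.*

I do not obtain the odd classes of $\Theta_{11}$, and I do not prove part 3 of Theorem A for all $k$.

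### Method

The curvature mechanism is that of [HLY, DHZ]. The new ingredient in Theorem A is topological. The families in [DHZ, CDZ, GG] come from semifree representations of $S^3$, where obstructions in $\pi_*(S^3)$ cost powers of many primes. We instead twist near an orbit with binary dihedral stabilizer. There an explicit self-map of $S^3$ removes all obstructions at the cost of a power of one odd prime, and the $G$-signature theorem identifies the resulting sphere.

Equivariant self-maps of degree zero go back to Conner and Floyd [CF]. The use of equivariant signatures in surgery follows Wall [Wa].

## 2. Star spheres and a signature formula

Let $G=S^3$ be the unit quaternions and $T\subset G$ the unit complex numbers. Let $V$ be an orthogonal representation of $G$ of dimension $n\ge7$. A *gauge map* is a smooth map $\beta:S(V)\to G$ with $\beta(gx)=g\beta(x)g^{-1}$.

Put $J_\beta(x)=\beta(x)x$. Equivariance gives $J_{\beta\beta'}=J_{\beta'}\circ J_\beta$, so $J_\beta$ is a diffeomorphism. It has degree one, since it factors through $G\times S(V)$, whose homology in degree $n-1$ is generated by $1\times S(V)$. Hence
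$$\beta\longmapsto\Sigma_\beta=D(V)\cup_{J_\beta}(-D(V))$$
is a homomorphism to $\Theta_n$. Denote its image by $\mathcal S(V)$. Its elements are the *star spheres* of [Sp, GG].

**Theorem 1** ([DHZ, Proposition 5.1], extending [HLY]). *Every element of $\mathcal S(V)$ admits a metric of positive sectional curvature.*

Section 5 constructs these metrics in the form needed for Theorem B.

Let $\mathbb R^{2a+1}$ be the representation of $G/\{\pm1\}=SO(3)$ on homogeneous harmonic polynomials of degree $a$. Let $G$ act on $\mathbb H$ by left multiplication. Put
$$V_{a,b}=\mathbb R^{2a+1}\oplus\mathbb H^b,\qquad c(t)=\frac{t+1}{t-1},$$
$$\Delta(a,b,q)=\frac1{16}\sum_{\substack{t^{2q}=1\\ t\ne\pm1}}c(t)^{2b+1}\bigl(c(t)^2-1\bigr)\prod_{\substack{2\le l\le a\\ l\ne q}}c(t^{2l}).$$

**Theorem 2.** *Let $(a,q)$ be $(3,3)$, $(5,3)$ or $(5,5)$, and suppose $n=\dim V_{a,b}=4k-1\ge11$. For some $e\ge0$, the number $q^e\Delta(a,b,q)$ is an integer and*
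$$q^e\Delta(a,b,q)\,\Sigma_M\in\mathcal S(V_{a,b}).$$

## 3. Proof of Theorem 2

Write $V=V_{a,b}$. Let $\Gamma=\langle e^{\pi i/q},j\rangle\subset G$ be the binary dihedral group of order $4q$. It has a normal subgroup $\mathbb Z_q$ and a Sylow 2-subgroup $H=\langle j\rangle$ of order four. Every element of $\Gamma\setminus T$ is conjugate in $\Gamma$ to $j$ or $j^{-1}$. Whenever $G$ is the target of an equivariant map, $\Gamma$ acts on it by conjugation.

### 3.1. An exceptional orbit

Let $\mathbb C_w$ be the complex line on which $t\in T$ acts by $t^w$. As a $T$-module,
$$\mathbb R^{2a+1}=\mathbb R\oplus\mathbb C_2\oplus\mathbb C_4\oplus\dots\oplus\mathbb C_{2a}.$$
The element $j$ acts on $\mathbb R$ by $(-1)^a=-1$, and on each $\mathbb C_{2l}$ by a reflection. Choose a unit vector $x_0\in\mathbb C_{2q}$ fixed by $j$.

We claim that the stabilizer of $x_0$ is $\Gamma$. Its image in $SO(3)$ contains the dihedral group of order $2q$ and meets $SO(2)$ in a group of order $q$. So the image is that dihedral group, an octahedral group, or an icosahedral group. The last two contain 9 and 15 half-turns $R$. An invariant polynomial of odd degree changes sign under each reflection $-R$, so it vanishes on at least nine planes. This is impossible in degree $a\le5$, which proves the claim.

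Let $W$ be the slice representation of $\Gamma$ at $x_0\in S(V)$. Then $V\cong\mathbb Rx_0\oplus\operatorname{Im}\mathbb H\oplus W$, so $\dim W=4k-5$. As a module over $\Gamma\cap T$,
$$W=\ell\oplus W_1,\qquad W_1=\mathbb C_1^{\,2b}\oplus\bigoplus_{2\le l\le a,\ l\ne q}\mathbb C_{2l},\tag{1}$$
where $\ell$ is a trivial real line. Since $a<2q$, no element $t\ne\pm1$ of $\Gamma\cap T$ has eigenvalue $1$ or $-1$ on $W_1$. Thus $\ell=W^{\mathbb Z_q}$. Comparing $\mathbb Z_q$-fixed subspaces in the decomposition of $V$ shows that $j$ acts on $\ell$ by $-1$.

Let $D\subset W$ be a small closed disc, and let $\Gamma$ act freely on $G\times D$ by $\gamma(u,x)=(u\gamma^{-1},\gamma x)$. A tubular neighbourhood of $Gx_0$ in $S(V)$ is
$$U=(G\times D)/\Gamma .$$
It has the $q$-fold cover $U_H=(G\times D)/H$.

A smooth $\Gamma$-map $\psi:D\to G$ that equals $1$ near $\partial D$ defines a gauge map. It is given by $\beta[u,x]=u\psi(x)u^{-1}$ on $U$, and by $\beta=1$ elsewhere. The diffeomorphism $J=J_\beta$ is supported in $U$, where
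$$J[u,x]=[u\psi(x),x].\tag{2}$$
The same formula defines a lift $J_H$ to $U_H$.

### 3.2. Construction of the twist

For $z,w\in\mathbb C$ with $|z|^2+|w|^2=1$, define
$$f(z+wj)=\frac{(z^q+w^q)+\bar zw\,j}{\left|(z^q+w^q)+\bar zw\,j\right|}.$$
The denominator never vanishes. The map $f:G\to G$ has three properties.

- It is $\Gamma$-equivariant. Indeed, conjugation by $t\in\Gamma\cap T$ sends $(z,w)$ to $(z,t^2w)$ with $t^{2q}=1$, and conjugation by $j$ sends it to $(\bar z,\bar w)$.
- It satisfies $f(t)=t^q$ for $t\in T$.
- It omits the value $j$. Indeed, $\bar zw>0$ forces $w=\lambda z\neq0$ with $\lambda>0$, and then $z^q+w^q\ne0$.

Put $G'=G\setminus\{j\}$. Stereographic projection from $j$ identifies $G'$ with a linear $H$-space. So there is a smooth $H$-equivariant contraction $k_\tau$ of $G'$ to the point $1$, which fixes $1$ throughout.

**Lemma 3.** *Let $K$ be obtained from a $\Gamma$-space $K_0$ by attaching finitely many equivariant cells whose stabilizers have order prime to $q$. For every $\Gamma$-map $g:K_0\to G$, some $f^{\circ N}\circ g$ extends equivariantly over $K$.*

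*Proof.* By induction it suffices to treat one cell $\Gamma/H'\times D^i$. By Sylow's theorem we may assume $H'\subset H$. The attaching map followed by $f\circ g$ sends $S^{i-1}$ into the contractible space $(G')^{H'}$. So it extends over $D^i$. ∎

**Lemma 4.** *There are a smooth $\Gamma$-map $\psi:D\to G'$, equal to $1$ near $\partial D$, and a homotopy of $\Gamma$-maps $\Psi_s:G\times D\to G$ with values in $G'$, such that:*

- *$\Psi_0=1$, $\Psi_1(u,x)=\psi(x)$, and $\Psi_s=1$ on $G\times\partial D$;*
- *the loop $\psi:D\cap\ell\to G^{\mathbb Z_q}=T$ has degree a power of $q$.*

*Proof.* Let $K=D/\partial D$. Its $\mathbb Z_q$-fixed set $K_0$ is a circle, which is $\Gamma$-homeomorphic to $T$ by a map sending the base point $*$ to $1$. All stabilizers outside $K_0$ have order prime to $q$. Lemma 3 gives a based $\Gamma$-map $\psi_0:K\to G$ whose degree on $K_0$ is a power of $q$.

Now put $I=[0,1]$ and consider the free $\Gamma$-space $G\times K\times I$. On the subspace $G\times(K\times\partial I\cup\{*\}\times I)$, take the map that is $\psi_0(x)$ for $s=1$ and is $1$ elsewhere. Apply Lemma 3 and then compose with $f$ once more. This gives $\Psi_s$, with $\psi=f^{\circ N}\circ\psi_0$. Equivariant approximation makes $\psi$ smooth and equal to $1$ near $\partial D$, without changing the other properties. ∎

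### 3.3. A normal cobordism

We use two standard facts. Write $F/O$ for the classifying space of smooth normal invariants.

**(N1)** A homotopy equivalence to a compact manifold $X$ that is a diffeomorphism on the boundary has a normal invariant in $[X/\partial X,F/O]$. This invariant is natural under finite covers. It vanishes exactly when the map is normally cobordant to the identity relative to the boundary [Wa, Chapter 10].

**(N2)** The space $F/O$ is an infinite loop space [BV]. Therefore, on finite CW pairs, pullback to a $q$-fold cover has $q$-primary kernel. Indeed, pullback followed by transfer is an isomorphism after inverting $q$ [Ad, Chapter 4].

Define a homotopy equivalence
$$h:U\times I\to U\times I,\qquad h([u,x],s)=([u\Psi_s(u,x),x],s).$$
It equals $J$ on $U\times1$ and is the identity on the rest of the boundary.

Lift $h$ to $U_H\times I$ and replace $\Psi_s$ by $k_\tau\circ\Psi_s$. This deforms the lift to the identity, and on the boundary the deformation is a smooth isotopy. By isotopy extension, the lift is homotopic to a diffeomorphism relative to the boundary. So by (N1) and (N2), the normal invariant of $h$ is killed by some power $d$ of $q$.

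Stack the maps $h\circ(J^i\times\mathrm{id})$, $0\le i<d$, along the interval. Normal invariants add under stacking, and are unchanged by precomposition with a diffeomorphism. We obtain a homotopy equivalence of $U\times I$ with trivial normal invariant, equal to $J^d$ on $U\times1$ and to the identity on the rest of the boundary.

By (2), $J^d$ corresponds to the pointwise power $\psi^d$. We rename these objects $\psi$, $\beta$, $J$ and $h$. They have the following properties.

**(a)** The degree $m$ of $\psi$ on $D\cap\ell$ is a power of $q$.

**(b)** The map $\psi$ is smoothly homotopic to $1$ through $H$-maps that equal $1$ near $\partial D$. Such a homotopy is the $d$th power of the one given by $k_\tau$.

**(c)** There is a normal cobordism $Z\to(U\times I)\times[0,1]$, relative to the boundary, from the identity to $h$.

Let $\widetilde Z\to Z$ be the $\Gamma$-cover pulled back from $G\times D\to U$, and put $Z_H=\widetilde Z/H$.

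**Lemma 5.** *We have $\Sigma_\beta=\pm\frac18\operatorname{sign}(Z)\,\Sigma_M$ and $\operatorname{sign}(Z_H)\in8\sigma_k\mathbb Z$.*

*Proof.* Place $U\times I$ in a collar of the equator $S(V)\subset S^n$. In $S^n\times[0,1]$, replace $(U\times I)\times[0,1]$ by $Z$. The resulting manifold $Z^+$ has a normal map to $S^n\times[0,1]$ with trivial target bundle, so it is stably parallelizable. Its ends are $S^n$ and $\pm\Sigma_\beta$.

The manifold $\partial(U\times I)$ has rational homology only in degrees $0$, $3$, $4k-5$ and $4k-2$. The complement of $U\times I$ in $S^n$ has rational homology only in degrees $0$ and $4k-5$. Since $k\ge3$, the Mayer–Vietoris sequence gives $H_{2k}(Z;\mathbb Q)\cong H_{2k}(Z^+;\mathbb Q)$. Thus $\operatorname{sign}Z^+=\operatorname{sign}Z$, which proves the first claim.

The manifold $U_H$ is a disc bundle of rank $n-4\ge7$ over the parallelizable 3-manifold $G/H$. It is stably parallelizable because it covers $U$. So the disc bundle is stably trivial, and hence trivial. Also, $G/H$ embeds in $S^{n-1}$ with trivial normal bundle. Therefore $U_H$ embeds in $S^{n-1}$.

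The argument for the first claim now shows that the sphere twisted by $J_H$ is $\pm\frac18\operatorname{sign}(Z_H)\Sigma_M$. By (b), $J_H$ is isotopic to the identity relative to the boundary. So that sphere is standard. ∎

### 3.4. The signature

Let $\operatorname{Sign}(\gamma,\widetilde Z)$ be the equivariant signature. The signature of a quotient of $\widetilde Z$ is the average of this character over the corresponding subgroup. Hence
$$4q\operatorname{sign}Z-4\operatorname{sign}Z_H=\sum_{\gamma\in\Gamma\setminus H}\operatorname{Sign}(\gamma,\widetilde Z).\tag{3}$$

The boundary $\partial\widetilde Z$ consists of two copies of $G\times D\times I$. They are glued by $(u,x)\mapsto(u\psi(x),x)$ over the top face and by the identity elsewhere.

Replace the factor $G$ by the unit ball of $\mathbb H$. This gives a $\Gamma$-equivariant 4-disc bundle $E$ with $\partial E=\partial\widetilde Z$. Its base is the double of $D\times I$, which is the linear sphere $S=S(W\oplus\mathbb R^2)$ of dimension $4k-4$.

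Since $k\ge3$, we have $H_{2k}(E)=0$. Novikov additivity [AS, §7] gives
$$\operatorname{Sign}(\gamma,\widetilde Z)=\operatorname{Sign}(\gamma,\widetilde Z\cup E).$$
For $\gamma\ne1$, the fixed set in this closed manifold is the sphere $S^\gamma$ in the zero section of $E$. We apply the $G$-signature theorem [AS, Theorem 6.12].

**Elements outside $T$.** We may assume $\gamma=j^{\pm1}$. By (b), $E$ is $H$-equivariantly a product. So all eigenbundles of $\gamma$ in the normal bundle of $S^\gamma$ are trivial. As $S^\gamma$ is a sphere of positive dimension, the fixed point formula gives zero.

**Elements $t\in\Gamma\cap T$ with $t\ne\pm1$.** The fixed set is $S^2=S(\ell\oplus\mathbb R^2)$. Its normal bundle is the sum of the trivial bundle $W_1$ and the $\mathbb H$-bundle clutched by right multiplication with a loop of degree $m$ in $T$.

Use right multiplication by $-i$ as the complex structure on $\mathbb H$. The second summand is then $\mathcal L\oplus\mathcal L$, where $c_1(\mathcal L)[S^2]=\pm m$ and $t$ acts by the scalar $t$.

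In this situation the fixed point formula reads
$$\operatorname{Sign}(t,\widetilde Z)=\pm\Bigl\langle\prod_\nu\frac{\lambda_\nu e^{2x_\nu}+1}{\lambda_\nu e^{2x_\nu}-1},[S^2]\Bigr\rangle .$$
The product runs over the normal line bundles, with eigenvalues $\lambda_\nu$ and first Chern classes $x_\nu$. The sign is independent of $t$, because the fixed set and the complex structure are.

Modulo $x_\nu^2$, each factor equals $c(\lambda_\nu)+(1-c(\lambda_\nu)^2)x_\nu$. By (1),
$$\operatorname{Sign}(t,\widetilde Z)=\pm2m\,c(t)^{2b+1}\bigl(c(t)^2-1\bigr)\prod_{2\le l\le a,\ l\ne q}c(t^{2l}).$$

The right side of (3) is therefore $\pm32m\Delta(a,b,q)$. Divide (3) by 32 and use Lemma 5. It follows that $m\Delta(a,b,q)$ is an integer and
$$q\,\Sigma_\beta=\pm m\,\Delta(a,b,q)\,\Sigma_M .$$
Since $\mathcal S(V)$ is a group and $m$ is a power of $q$, Theorem 2 follows. ∎

## 4. Proof of Theorem A

We use the identities $c(-t)=1/c(t)$ and $c(t^{-1})=-c(t)$.

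**Part 1.** Let $\zeta$ be a primitive cube root of unity and put $\alpha=c(\zeta)$, so that $\alpha^2=-1/3$. For $t=\pm\zeta$, the product in the definition of $\Delta(a,b,3)$ equals $\alpha$ if $a=3$. It equals $-\alpha^3=\alpha/3$ if $a=5$.

For $a=3$, the terms $t=\zeta$ and $t=-\zeta$ are $-\frac43(-3)^{-b-1}$ and $\frac43(-3)^{b+1}$. There are two choices of $\zeta$, so
$$\Delta(3,b,3)=3\,\Delta(5,b,3)=\frac{(-3)^{b+1}-(-3)^{-b-1}}6=\pm\,3^{-b-2}\cdot\frac{9^{b+1}-1}2 .$$

The prime 3 does not divide $\sigma_k$. Indeed, $2^{2k-1}-1\equiv1\pmod3$, and 3 divides the denominator of $B_{2k}$ by the von Staudt–Clausen theorem. So powers of 3 act invertibly on $bP_{4k}$, and Theorem 2 gives
$$\tfrac12(9^{k-1}-1)\Sigma_M\in\mathcal S(V_{3,k-2}),\qquad\tfrac12(9^{k-2}-1)\Sigma_M\in\mathcal S(V_{5,k-3}).\tag{4}$$
Theorem 1 now proves part 1.

**Part 2.** Put $u_\mu=(9^\mu-1)/8$. Part 1 covers the subgroups $4u_\mu\,bP_{4k}$ for $\mu=k-1$ and $\mu=k-2$.

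Let $\Sigma\in4\,bP_{4k}$ have order a power of a prime $p$. Since $u_{k-1}-9u_{k-2}=1$, one of these two numbers $u_\mu$ is prime to $p$. Then $\Sigma$ is a multiple of $u_\mu\Sigma$, so it lies in $4u_\mu\,bP_{4k}$.

**Part 3.** Let $\mu$ be the odd one of $k-1$ and $k-2$. Then $u_\mu$ is odd, so $4u_\mu\,bP_{4k}$ has index $4\gcd(u_\mu,\sigma_k)$ in $bP_{4k}$. The relevant prime factorizations are as follows.

| $k$ | $u_\mu$ | $2^{2k-1}-1$ | $N_k$ |
|---|---|---|---|
| 3 | 1 | 31 | 1 |
| 4 | 7·13 | 127 | 1 |
| 5 | 7·13 | 7·73 | 1 |
| 6 | 11²·61 | 23·89 | 691 |
| 7 | 11²·61 | 8191 | 1 |
| 8 | 547·1093 | 7·31·151 | 3617 |
| 9 | 547·1093 | 131071 | 43867 |
| 10 | 7·13·19·37·757 | 524287 | 283·617 |
| 11 | 7·13·19·37·757 | 7²·127·337 | 131·593 |
| 12 | 23·67·661·3851 | 47·178481 | 103·2294797 |
| 13 | 23·67·661·3851 | 31·601·1801 | 657931 |
| 14 | 398581·797161 | 7·73·262657 | 9349·362903 |
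| 15 | 398581·797161 | 233·1103·2089 | 1721·1001259881 |
| 16 | 7·11²·13·31·61·271·4561 | 2147483647 | 37·683·305065927 |

The index is 4, except for $k=5$ and $k=11$, where it is 28. In those two cases $\mu=k-2\in\{3,9\}$ and the representation is $V_{5,\mu-1}$. So we can also use $q=5$ in the same representation.

Let $\zeta$ be a primitive fifth root of unity, and put $\alpha=c(\zeta)$, $\alpha'=c(\zeta^2)$ and $y=\alpha^2$. For $t=\pm\zeta$, the product in $\Delta(5,\mu-1,5)$ is $\alpha^2\alpha'$. These two terms add up to
$$\alpha\alpha'(y-1)(y^\mu-y^{-\mu}).$$
For $\zeta=e^{\pm2\pi i/5}$ we have $y=-1-2/\sqrt5$ and $\alpha\alpha'=-1/\sqrt5$. Writing $\operatorname{Tr}$ for the trace from $\mathbb Q(\sqrt5)$ to $\mathbb Q$, we obtain
$$20\,\Delta(5,\mu-1,5)=\operatorname{Tr}\bigl[(1+\sqrt5)(y^\mu-y^{-\mu})\bigr].$$

The Galois conjugate $y'$ satisfies $yy'=1/5$. For $\mu=3,9$, this gives $y^{-\mu}=5^\mu(y')^\mu\equiv-(y')^\mu\pmod7$. Hence the right side is congruent to $2\operatorname{Tr}y^\mu$ modulo 7.

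From $\operatorname{Tr}y=-2$ and $yy'\equiv3$, we compute $\operatorname{Tr}y^3\equiv3$ and $\operatorname{Tr}y^9\equiv1\pmod7$. So the group $\mathcal S(V_{5,\mu-1})$ contains $28\Sigma_M$ and also some $v\Sigma_M$ with $7\nmid v$. It therefore contains $4\Sigma_M$. ∎

## 5. The metrics

We give a version of the construction of [HLY, DHZ] that needs no smoothing of corners. This lets us follow its path component among metrics of positive scalar curvature.

### 5.1. Setup

Let $M=S^n$ have polar coordinates $(t,x)\in[0,L]\times S(V)$ and metric
$$g_M=dt^2+\rho(t)^2g_{S(V)}.$$
Form a principal right $G$-bundle $P_\beta\to M$ by gluing the trivial bundles over $\{t<L\}$ and $\{t>0\}$ via $u_2=\beta(x)^{-1}u_1$.

The *star action* $g(t,x,u)=(t,gx,gu)$ is well defined and free. The coordinates $y_i=u_i^{-1}x$ on its quotient satisfy $y_2=J_\beta(y_1)$. So the quotient is $\Sigma_\beta$.

For a star-invariant connection $\omega$ and a smooth function $\varphi=\varphi(t)$ on $M$, give $P_\beta$ the star-invariant metric
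$$g_M+r^2|\omega|^2,\qquad r^2=\varepsilon e^{\varepsilon\varphi},\tag{5}$$
where $G$ has curvature one. Give $\Sigma_\beta$ the quotient metric. By O'Neill's formula, its sectional curvatures are at least those of the corresponding planes orthogonal to the star orbits. Put
$$\theta=d\log r=\tfrac\varepsilon2d\varphi,\qquad \mathcal N=-r^{-1}\operatorname{Hess}r=-\tfrac\varepsilon2\operatorname{Hess}\varphi-\tfrac{\varepsilon^2}4d\varphi\otimes d\varphi .$$

We quote the curvature formula for (5) from [DHZ, Lemma 4.1 and its proof]; see also [HLY, §3.1]. Split two tangent vectors into $\omega$-horizontal and vertical parts, $X+\xi$ and $Y+\eta$. Set
$$h=|X\wedge Y|,\qquad \gamma=X\otimes\eta-Y\otimes\xi,\qquad v=|\xi\wedge\eta|.$$
If $r\le1$ and $|\theta|\le1$, their unnormalized sectional curvature is
$$\mathcal K=\mathcal K_M(X,Y)+\mathcal N(\gamma,\gamma)+(r^{-2}-|\theta|^2)v^2+\mathcal E,\tag{6}$$
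where $\mathcal N$ acts on the horizontal factor of $\gamma$ and
$$|\mathcal E|\le C_0\bigl(r^2h^2+r^2|\gamma|^2+rh|\gamma|+hv+r|\gamma|v\bigr).$$
The constant $C_0$ depends only on bounds for the curvature of $\omega$ and its first covariant derivative. On open sets where $\omega$ is flat, $\mathcal E=0$.

### 5.2. Positive sectional curvature

Let $\omega_1,\omega_2$ be the product connections of the two charts. Take $\omega=(1-\chi(t))\omega_1+\chi(t)\omega_2$, where $\chi=0$ near $0$ and $\chi=1$ for $t\ge1$. This connection is star-invariant.

**The cap $t\le\pi/3$.** Here take $\rho=\sin t$, which fixes $C_0$. Take $\varphi=A\cos t$ with $A>5(2C_0+3C_0^2)$.

For small $\varepsilon$ we have $r^2\le2\varepsilon$, $\mathcal N\ge\varepsilon A/5$ and $r^{-2}-|\theta|^2\ge1/(3\varepsilon)$. Young's inequality in (6) gives
$$\mathcal K\ge\left(\tfrac12-2C_0\varepsilon\right)h^2+\varepsilon\left(\tfrac A5-2C_0-3C_0^2\right)|\gamma|^2+\left(\tfrac1{3\varepsilon}-C_0^2-1\right)v^2 .$$
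This is positive on every plane when $\varepsilon$ is small.

**The region $t\ge\pi/3$.** Here $\omega=\omega_2$. Let $\kappa:\operatorname{Im}\mathbb H\to T_pM$ be the infinitesimal action. It is tangent to the levels of $t$, and $\|\kappa\|\le\lambda\rho$ for a constant $\lambda$ depending only on $V$.

Identify vertical vectors isometrically with $\operatorname{Im}\mathbb H$ by right translation and scaling. Then $X+\xi$ is orthogonal to the star orbit exactly when $\xi=-r^{-1}\kappa^*X$. So every plane of such vectors has a basis for which $X,Y$ are orthonormal in $M$. For this basis,
$$\gamma=-r^{-1}\gamma_0,\qquad\gamma_0=X\otimes\kappa^*Y-Y\otimes\kappa^*X.$$
As $\varepsilon\to0$, the tensor $r^{-2}\mathcal N$ converges uniformly to $-\frac12\operatorname{Hess}\varphi$. By (6) and compactness, it suffices to arrange
$$\mathcal K_M(X,Y)>\tfrac12\operatorname{Hess}\varphi(\gamma_0,\gamma_0).\tag{7}$$

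Rotate the basis so that $Y\perp\partial_t$, and write $X=X_t\partial_t+X'$ with $X'\perp\partial_t$. Then
$$\mathcal K_M(X,Y)=-\frac{\rho''}\rho X_t^2+\frac{1-\rho'^2}{\rho^2}|X'|^2 .$$
The radial and tangential parts of $\gamma_0$ have squared norms at most $\lambda^2\rho^2X_t^2$ and $2\lambda^2\rho^2|X'|^2$. The corresponding eigenvalues of $\operatorname{Hess}\varphi$ are $\varphi''$ and $\varphi'\rho'/\rho$. Thus (7) follows from
$$-\frac{\rho''}\rho>\tfrac12\lambda^2\rho^2(\varphi'')_+,\qquad\frac{1-\rho'^2}{\rho^2}>\lambda^2\rho\,(\varphi'\rho')_+ .\tag{8}$$

Choose $0<\delta<1/2$ with $\lambda^2A\delta<3/4$. Put $t_1=\pi/2+2/\delta$ and $L=t_1+\delta\arccos\delta$. Choose a smooth $\rho$ with $\rho''<0$ on $(0,L)$ and
$$\rho=\sin t\ \text{ on }[0,\pi/2],\qquad\rho=\delta\sin\frac{L-t}\delta\ \text{ on }[t_1,L].$$
This is possible: on $[\pi/2,t_1]$ the function $-\rho'$ must increase from $0$ to $\delta$, and its required integral $1-\delta\sqrt{1-\delta^2}$ lies in $(0,2)$.

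Since $L-t_1>\delta$, we can extend $\varphi$ so that it is constant near $L$ and
$$-A\le\varphi'\le0,\qquad\varphi''\le0\ \text{ on }[0,t_1],\qquad\varphi''\le2A/\delta\ \text{ on }[t_1,L].$$
Now (8) holds on each interval.

- On $[\pi/3,\pi/2]$, both right sides vanish.
- On $[\pi/2,t_1]$, the first right side vanishes. The second inequality has left side at least $3/4$ and right side at most $\lambda^2A\delta$.
- On $[t_1,L)$, both left sides equal $\delta^{-2}$ and both right sides are at most $\lambda^2A\delta$.

At the pole $t=L$, (7) holds because $\gamma_0=0$. Hence the quotient metric on $\Sigma_\beta$ has positive sectional curvature for all sufficiently small $\varepsilon$.

### 5.3. A distinguished component of positive scalar curvature

Call $(L,\rho,\varphi,\omega)$ *admissible* if:

- $\rho$ is concave, and $g_M$ is smooth and positively curved near both poles;
- $\varphi(t)$ is smooth on $M$;
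- $\omega$ is a star-invariant connection.

The data of §5.2 are admissible. Any two admissible choices on $P_\beta$ are joined by a path of admissible choices: first rescale $g_M$ to make the lengths $L$ agree, and then interpolate linearly.

**Lemma 6.** *For a compact family of admissible data, the quotient metrics have positive scalar curvature for all sufficiently small $\varepsilon$.*

*Proof.* The base has nonnegative curvature. Planes tangent to the levels of $t$, and all planes at the poles, have curvature at least some $c_0>0$.

For an orthonormal pair in $P_\beta$ we have $h,|\gamma|,v\le1$. Also $v^2/(3\varepsilon)-C_0v\ge-\frac34C_0^2\varepsilon$. So (6) gives
$$\mathcal K\ge\mathcal K_M(X,Y)-C\sqrt\varepsilon,$$
with $C$ uniform in the family.

At each point, the vectors that are $\omega$-horizontal, orthogonal to the star orbit, and tangent to the level of $t$ form a space of dimension at least $n-4\ge2$. At the poles we omit the last condition. Choose an orthonormal pair in this space and complete it to an orthonormal basis of the normal space of the star orbit. O'Neill's formula bounds the scalar curvature of the quotient below by $2c_0-n^2C\sqrt\varepsilon$. ∎

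Thus $\beta$ determines one path component of the space of positive scalar curvature metrics on $\Sigma_\beta$. By §5.2, this component contains a metric of positive sectional curvature.

## 6. Proof of Theorem B

Let $n=4k-1\ge7$. Kreck and Stolz [KS, §2] associate a rational number $s(\Sigma,g)$ to an oriented homotopy $n$-sphere with a metric of positive scalar curvature. We use the following properties.

**(KS1)** The number $s$ is constant along paths of such metrics and changes sign with the orientation. Its absolute value is constant on path components of their moduli space.

**(KS2)** Let $Q$ be a compact spin $4k$-manifold with vanishing real Pontryagin classes, whose boundary is a union of homotopy spheres. Give it a metric that is a product near the boundary and has positive scalar curvature there. Then the sum of $s$ over the boundary components is
$$\operatorname{ind}D^+_Q+\frac{\operatorname{sign}Q}{2^{2k+1}(2^{2k-1}-1)}.$$
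The Dirac index here is an integer. It vanishes if the metric has positive scalar curvature on all of $Q$.

Let $s(\beta)$ be the value of $s$ on the component defined in §5.3.

**Lemma 7.** *For gauge maps $\beta,\beta'$ on $S(V)$, we have $s(\beta\beta')=s(\beta)+s(\beta')$.*

*Proof.* Take $\varphi=0$, and take $\rho$ symmetric about $L/2$ and constant near $L/2$. Present $P_{\beta\beta'}$ by three product charts, with transition $\beta^{-1}$ in $\{t<L/2\}$ and transition $(\beta')^{-1}$ in $\{t>L/2\}$. Interpolate the three product connections, using the middle one near $L/2$. Do the same for the pairs $(\beta,1)$ and $(1,\beta')$, with one small $\varepsilon$ for all three bundles.

Cut the quotients at $t=L/2$. We obtain three discs $D_1,D_2,D_3$ of positive scalar curvature, with product collars on one Riemannian manifold $Y\cong S^{n-1}$, such that
$$\Sigma_\beta=D_1\cup-D_2,\qquad\Sigma_{\beta'}=D_2\cup-D_3,\qquad\Sigma_{\beta\beta'}=D_1\cup-D_3 .$$
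Here $D_2$ is the untwisted half. The manifold $Y$ also has positive scalar curvature.

Give a hexagon $\Pi$ a metric with right-angled corners that is a product near each side. Scale it up until $Y\times\Pi$ has positive scalar curvature. Along three alternate sides $I_1,I_2,I_3$, attach $D_i\times I_i$ to $Y\times I_i$.

The resulting manifold $Q$ has positive scalar curvature and is a product near its boundary. It is homotopy equivalent to $S^n\vee S^n$. So it is spin, and its Pontryagin classes and signature vanish.

Its oriented boundary is $\Sigma_\beta\sqcup\Sigma_{\beta'}\sqcup-\Sigma_{\beta\beta'}$, with the cylinders over $Y$ lengthened. Lengthening a cylinder does not change $s$, by (KS1). The lemma now follows from (KS2). ∎

Each sphere $\Sigma$ in Theorem B lies in a group $\mathcal S(V)$ that also contains some $v\Sigma_M$ with $2^{2k-2}\nmid v$. The choices are as follows.

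- In dimension 7, take $V=\operatorname{Im}\mathbb H\oplus\mathbb H$ with the conjugation action. Then $\mathcal S(V)=\Theta_7$ by [DPR, Theorem 1]; see [HLY, §2]. Take $v=1$.
- For $2\Theta_{11}$, take $V=\mathbb R^3\oplus\mathbb H^2$ with trivial action on $\mathbb R^3$. Then $2\Theta_{11}\subset\mathcal S(V)$ by [DHZ, §3]. Take $v=2$.
- For the spheres in Theorem A, take $V$ and $v=\frac12(9^\mu-1)$ from (4), where $\mu\in\{k-1,k-2\}$. The 2-adic valuation of $v$ is $2+\operatorname{ord}_2\mu\le k<2k-2$.

Choose gauge maps $\beta,\beta_0$ on $S(V)$ with $\Sigma_\beta=\Sigma$ and $\Sigma_{\beta_0}=v\Sigma_M$. Apply (KS2) to a parallelizable manifold of signature $8v$ bounded by $\Sigma_{\beta_0}$. This gives
$$s(\beta_0)\equiv\frac{v}{2^{2k-2}(2^{2k-1}-1)}\pmod{\mathbb Z},$$
so $s(\beta_0)\ne0$.

For every $N\ge0$, the gauge map $\beta\beta_0^{N\sigma_k}$ defines the same oriented sphere $\Sigma$. By Section 5 and Lemma 7, it gives a metric of positive sectional curvature on $\Sigma$ with invariant
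$$s(\beta)+N\sigma_k\,s(\beta_0).$$
These numbers take infinitely many absolute values. By (KS1), the metrics lie in infinitely many path components of the moduli space of positive scalar curvature metrics. They therefore lie in infinitely many path components of the moduli space of positive sectional curvature metrics. ∎
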